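\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\usepackage[hmargin=3cm,vmargin=2.4cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand\pr{\noindent\textit{Proof} : }
\newcommand\End{\operatorname{End}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\T{\mathbb{T}}
\renewcommand\P{\mathbb{P}}
\renewcommand\O{\mathcal{O}}

\begin{document}
\title{Plane quartics with Ceresa cycle of order six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the Ceresa cycle of a smooth quartic $aX(Y^3-Z^3)+bY(Z^3-X^3)+cZ(X^3-Y^3)=0$ has order exactly $6$ in the Chow group of its Jacobian $J$. For $(a,b,c)=(1,2,3)$ we have $\End(J)=\Z$, and the order is still $6$ modulo algebraic equivalence. We also prove that this is the only family of plane quartics with torsion Ceresa cycle which has at least two moduli.
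\end{abstract}
\maketitle

\section{Introduction}
Let $C$ be a smooth complex curve of genus $3$, with Jacobian $J$. A divisor class $e$ of degree $1$ defines a curve $C_e=\{x-e\mid x\in C\}$ in $J$, and its opposite $C_e^-$. The \emph{Ceresa cycle} is $\mathfrak{z}_e:=[C_e]-[C_e^-]\in CH_1(J)$. Its class $\mathfrak{z}(C)$ modulo algebraic equivalence does not depend on $e$, nor does its image $\nu(C)$ in the primitive intermediate Jacobian. Both classes vanish for hyperelliptic curves, and have infinite order for a very general curve \cite{C}.

Beauville and Schoen \cite{BS} found a plane quartic for which $\mathfrak{z}(C)$ is torsion, by using an automorphism of order $9$. Further examples, including some with torsion in the Chow group, are due to Qiu and Zhang \cite{QZ} and to Laga and Shnidman \cite{LS}. All these Jacobians have extra endomorphisms, and \cite{LS} points out the lack of a non-hyperelliptic example with $\End(J)=\Z$. Recently Deng \cite{D} found a surface in the moduli space $M_3$ on which $6\nu=0$, and whose very general point is a quartic with $\End(J)=\Z$. His method is infinitesimal and concerns only $\nu$; it leaves open whether the cycle itself is torsion.

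We prove here that it is torsion, and that its order is exactly $6$. When $\End(J)=\Z$ this is also its order modulo algebraic equivalence, and we give explicit examples over $\Q$ (Theorem \ref{main}). The relation comes from collinear triples of points on $C$. We then prove that the surface is unique (Theorem \ref{unique}): every irreducible subvariety of $M_3$ of dimension $\geq 2$ on which $\nu$ is torsion is either this surface or a family of hyperelliptic curves. Kerr and Tayou \cite{KT} had shown that the torsion locus of $\nu$ has finitely many positive-dimensional components with generic Mumford--Tate group.

\section{Main result}
\begin{thm}\label{main}
Let $a,b,c\in\C$ have distinct cubes, and let $C\subset\P^2$ be the quartic
\[F:=aX(Y^3-Z^3)+bY(Z^3-X^3)+cZ(X^3-Y^3)=0\,.\]
\begin{enumerate}
\item $C$ is smooth, and for every $e$ with $4e=K_C$ the cycle $\mathfrak{z}_e$ has order $6$ in $CH_1(J)$.
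\item If $\End(J)=\Z$, then $\mathfrak{z}(C)$ has order $6$.
\item We have $\End(J)=\Z$ if $(a,b,c)$ is very general, and also if $(a,b,c)\in\Z^3$ is congruent to $(1,2,3)$ modulo $455$.
\end{enumerate}
\end{thm}
\pr We first look at the singular members of the net. For $a=b=1$ we have
\begin{equation}\label{split}
F=(Y-X)\bigl(Z^3+XY(X+Y)-cZ(X^2+XY+Y^2)\bigr)\,.
\end{equation}
With $u=X+Y$, $v=X-Y$, $Z=1$, the cubic factor becomes $v^2(u+c)=u^3-3cu^2+4$. For $c^3\neq1$, in any characteristic $\neq2,3$, this is a smooth cubic $E_c$ transversal to the line $X=Y$, and
\begin{equation}\label{j}
j(E_c)=27c^3(c^3+8)^3/(c^3-1)^3\,.
\end{equation}
The three nodes force the discriminant of $F$, which has degree $27$, to be divisible by $(a-b)^3$. By permuting the variables and multiplying them by cube roots of unity, we see that it equals $\kappa\,(a^3-b^3)^3(b^3-c^3)^3(c^3-a^3)^3$ for an integer $\kappa$. For $(a,b,c)=(0,1,-1)$ the equation is $8X^3(Y+Z)=(Y+Z)^4-(Y-Z)^4$, so we get the curve
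\[C_0:\quad y^3=x^4-1\,,\]
which is smooth in characteristic $\neq 2,3$. Hence $C$ is smooth, in all these characteristics, when $a^3,b^3,c^3$ are distinct.

\begin{lem}\label{diag}
The small diagonal $\delta\in CH_1(C^3)_\Q$ lies in the subspace $\mathcal{N}$ spanned by the curves on which one of the three projections $C^3\to C$ is constant.
\end{lem}
\pr Let $D$ be a smooth projective curve, possibly disconnected. For morphisms $p,q,r:D\to C$, let $[p,q,r]$ be the class of $(p,q,r)_*[D]$ modulo $\mathcal{N}$. If the class of $\sum_i p_i(x)$ in $\Pic(C)$ does not depend on $x\in D$, then
\begin{equation}\label{lin}
\textstyle\sum_i\,[p_i,q,r]=0\,,
\end{equation}
and similarly in the other two positions. Indeed, by the seesaw principle the sum of the graphs of the $p_i$ in $C\times D$ is linearly equivalent to a combination of fibres of the two projections; push this relation forward by $1_C\times(q,r)$.

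Consider the three equations
\begin{equation}\label{cubics}
X^3=s(aX+1)\,,\qquad Y^3=s(bY+1)\,,\qquad Z^3=s(cZ+1)\,.
\end{equation}
They imply $F=0$. Let $D$ be the smooth compactification of the curve which parametrizes a general $s$ together with orderings $(X_i)$, $(Y_j)$, $(Z_k)$ of their roots. The group $\mathfrak{S}_3^3$ acts on $D$, and permutes the $27$ morphisms
\[p_{ijk}=(X_i:Y_j:Z_k):D\to C\,.\]
These have the same degree $d$, and $d>0$. Indeed, for $s\neq 0$ the numbers $aX,bY,cZ$ are not all equal, since $a^3\neq b^3$. So the relation $(X^3,Y^3,Z^3)=A\,(aX,bY,cZ)+B\,(1,1,1)$ determines $A$ and $B$, and $s=A^3/B^2$ is a function of the point $(X:Y:Z)$.

The four points $p_{1jk},p_{2jk},p_{3jk},(1:0:0)$ of $C$ are distinct and collinear. Thus (\ref{lin}) applies to the sum over $i$, and likewise to the sums over $j$ and over $k$. Now let $\varphi(i,i',i'')$ be a function on $\{1,2,3\}^3$ which is invariant under the diagonal action of $\mathfrak{S}_3$, and has sum zero in each variable. Then $\varphi(i,i',i'')=\varepsilon\,\varphi(1,1,1)$, where $\varepsilon=-\frac12$ if exactly two indices are equal, and $\varepsilon=1$ otherwise. We apply this to the $X$-, $Y$- and $Z$-indices in turn. Writing $p_i:=p_{iii}$, we get
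\[[p_i,p_{i'},p_{i''}]=\varepsilon^3\,[p_1,p_1,p_1]=\varepsilon^3 d\,\delta\,.\]

The roots of each equation in (\ref{cubics}) have sum zero, so $p_1,p_2,p_3$ are collinear. They are distinct: otherwise all three would coincide, the triples $(X_i)$ and $(Y_i)$ would be proportional, and this gives $a^3=b^3$. The fourth point of $C$ on their line defines a morphism $q:D\to C$, with $p_1+p_2+p_3+q\sim K_C$. Using (\ref{lin}) three times, we find modulo $\mathcal{N}$
\[(\deg q)\,\delta=[q,q,q]=-\sum_{i,i',i''}[p_i,p_{i'},p_{i''}]=-\Bigl(9-\frac{18}{8}\Bigr)d\,\delta\,.\]
Since $\deg q\geq0$ and $d>0$, it follows that $\delta\in\mathcal{N}$.\qed

\begin{lem}\label{end}
Assertion {\rm (3)} holds.
\end{lem}
\pr By specialization it is enough to treat the case $(a,b,c)\equiv(1,2,3)$ modulo $5\cdot7\cdot13$. Modulo $5$, in the coordinates $(x_1,x_2,x_3)=(aX,bY,cZ)$, the curve is smooth with equation
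\[f:=t_1x_1^3(x_2-x_3)+t_2x_2^3(x_3-x_1)+t_3x_3^3(x_1-x_2)=0\,,\qquad (t_1,t_2,t_3)=(1,2,3)\,.\]
The entries of its Hasse--Witt matrix are the coefficients of $x_i^8x_j^4x_k^4$ and $x_i^9x_j^3x_k^4$ in $f^4$, namely $-t_i^2t_jt_k$ and $t_i^3(t_j+2t_k)$. This gives
\[\begin{pmatrix}4&3&2\\1&3&0\\0&3&2\end{pmatrix},\]
whose characteristic polynomial $P=T^3+T^2+3T+1$ is irreducible over $\F_5$. The characteristic polynomial of Frobenius is congruent to $T^3P$ \cite{M}. So the reduction of $J$ is simple over $\F_5$, and Frobenius has nonzero trace. By the first property Frobenius permutes transitively the isotypic components of $J_{\bar\Q}$; by the second there cannot be three of them. Hence $J_{\bar\Q}$ is isotypic.

We have $a^3\equiv b^3$ modulo $7$ and $a^3\equiv c^3$ modulo $13$, so both reductions are of the form (\ref{split}). At these primes $J$ reduces to an extension of an elliptic curve by a torus of dimension $2$. Thus $J$ is not isogenous to the cube of an elliptic curve, so it is absolutely simple. The division algebra $\End(J)\otimes\Q$ then embeds in the endomorphism algebras of both elliptic curves. By (\ref{j}) their invariants are $0\in\F_7$ and $1728\in\F_{13}$. They are ordinary, with endomorphism algebras $\Q(\sqrt{-3})$ and $\Q(i)$. Therefore $\End(J)=\Z$.\qed

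\begin{lem}\label{tors}
If $4e=K_C$, then $\mathfrak{z}_e$ is torsion.
\end{lem}
\pr By specialization we may assume that $(a,b,c)$ is very general, so that $J$ has Picard number $1$. We use the grading of \cite{B}: $n_*$ acts by $n^{2k+s}$ on the summand $CH_k(J)_{(s)}$ of $CH_k(J)_\Q$, and $0\leq s\leq 3-k$ for $k=0,1$. The Pontryagin product $*$ respects this grading, the map $y\mapsto[y]_{(1)}$ is a homomorphism, and $CH_1(J)_{(0)}\cong NS(J)_\Q$ is spanned by $[C_e]_{(0)}$. We have $\mathfrak{z}_e=2[C_e]_{(1)}$.

For $\varnothing\neq I\subset\{1,2,3\}$ let $m_I:C^3\to J$ be the map $\sum_{i\in I}(x_i-e)$, and put $\Phi=\sum(-1)^{3-|I|}(m_I)_*$. Then $\Phi(\delta)_{(1)}=(27-24+3)[C_e]_{(1)}$. On the other hand $\Phi$ maps $\mathcal{N}$ to combinations of cycles $[y]*W-W$, and such a cycle has component $[y]_{(1)}*W_{(0)}$ in degree $1$. As $J$ is divisible, Lemma \ref{diag} gives $[C_e]_{(1)}=[y]_{(1)}*[C_e]_{(0)}$ for some $y\in J$.

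This means that $\mathfrak{z}_{e+y}=0$ in $CH_1(J)_\Q$. The Pontryagin squares of $C_{e+y}$ and $C_{e+y}^-$ are twice a theta divisor and twice its translate by $4(e+y)-K_C=4y$. So $y$ is torsion, $[y]_{(1)}=0$, and $\mathfrak{z}_e=0$ in $CH_1(J)_\Q$.\qed

\medskip
Let $\mathscr{J}=H_3(J,\mathbb{R})/H_3(J,\Z)$ be the intermediate Jacobian, and $\nu_e\in\mathscr{J}$ the Abel--Jacobi image of $\mathfrak{z}_e$. The Pontryagin product with $[C]$ defines an embedding $\iota:J\to\mathscr{J}$, and $\nu_{e-y}=\nu_e+2\iota(y)$. By definition $\nu(C)$ is the class of $\nu_e$ in $\mathscr{J}/\iota(J)$.

\begin{lem}\label{six}
If $4e=K_C$, then $\nu_e$ and $\nu(C)$ have order $6$.
\end{lem}
\pr A continuous section of a bundle of real tori which takes only torsion values is locally constant. By Lemma \ref{tors} we may therefore assume $C=C_0$. Let $\infty$ be the point at infinity, and let $\sigma,\sigma'$ be the automorphisms of orders $3$ and $4$ which multiply $y$ by $e^{2\pi i/3}$ and $x$ by $i$ respectively. They fix $\infty$, hence $\nu_\infty$.

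The upper bound is that of \cite[Remark 1.3]{D}. Using the basis $dx/y$, $dx/y^2$, $x\,dx/y^2$ of $H^0(K_C)$, we see that $\sigma'$ has eigenvalues $i,-1,-i$ on each of the two eigenspaces of $\sigma$ in $H^1(C,\C)$. So $\sigma'=-1$ on $H^3(J,\C)^\sigma$, that is, $(1+\sigma')(1+\sigma+\sigma^2)=0$ on $H^3(J)$. Hence $6\nu_\infty=0$. Since $4(e-\infty)=0$, we also have $6\nu_e=0$.

Suppose that $m\nu(C)=0$, so that $m\nu_\infty=\iota(w)$ with $w\in J$. The point $w$ is fixed by $\sigma$ and $\sigma'$. The corresponding quotient curves are rational, so $3w=4w=0$; thus $m\nu_\infty=0$. We have to show that $m$ is divisible by $2$ and by $3$.

If $m$ is odd, then $3\nu_\infty=0$. The Klein four-group permuting the branch points of the cyclic cover $y:C\to\P^1$ lifts to $C$, so some automorphism takes $\infty$ to $\infty':=(0,-1)$. Then $3\nu_{\infty'}=0$, whence $6(\infty-\infty')=0$. As $4\infty\sim4\infty'$ we get $2\infty\sim2\infty'$, which is impossible on a smooth quartic.

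For the prime $3$ we use the equivariant cohomology of $G:=\langle\sigma\rangle$ (the group cohomology class below is of the kind considered in \cite{BLLS}). Let $F^\bullet$ be the Leray filtration of $H^*_G(J,\Z)$, and $z\in F^1H^4_G(J,\Z)$ the class of $C_\infty-C_\infty^-$. Since $m\nu_\infty=0$, the cycle $m(C_\infty-C_\infty^-)$ bounds an integral chain $\Gamma$ on which all translation-invariant $3$-forms have integral zero. Hence $g\Gamma-\Gamma=0$ in $H_3(J,\Z)$ for all $g\in G$. Up to sign, this cocycle represents the image of $mz$ in $F^1/F^2\subset H^1(G,H^3(J,\Z))$. Thus $mz\in F^2$.

Let $P_1,\dots,P_4$ be the points of $C$ with $y=0$. The group $J^G\cong\F_3^3$ is generated by the $P_i-\infty$, whose sum is zero. For $k=1,2,3$ let $\chi_k:J^G\to\F_3$ take the value $-1$ at $P_k-\infty$, the value $1$ at $P_4-\infty$, and $0$ at the other two. Put $\Lambda=H_1(J,\Z)$. The composition
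\[\Lambda\rtimes G\longrightarrow\Lambda/(1-\sigma)\Lambda\cong J^G\xrightarrow{\ \chi_k\ }\F_3\]
is an element of $H^1_G(J,\F_3)$. Its Bockstein $\alpha_k\in H^2_G(J,\Z)$ is torsion, so it lies in $F^1$. It satisfies $(-1_J)^*\alpha_k=-\alpha_k$, and restricts to $\chi_k(x)u$ at each $x\in J^G$, where $u$ generates $H^2(G,\Z)$.

On $C^G$ the class $\alpha:=\alpha_1\alpha_2\alpha_3$ is therefore $u^3$ at $P_4$, and $0$ elsewhere. The restriction $H^6_G(C,\Z)\to H^6_G(C^G,\Z)$ is injective, so $\alpha_{|C}=\pm u^2[P_4]$, and
\[\int_J z\,\alpha=2\int_{C}\alpha=\pm2u^2\neq0\quad\text{in }H^4(G,\Z)\cong\Z/3\,.\]
But $mz\alpha$ lies in $F^5H^{10}_G(J,\Z)$, on which $\int_J$ vanishes. Hence $3\mid m$.\qed

\medskip
\noindent\emph{End of the proof of Theorem \ref{main}} : On a smooth complex projective variety, the Abel--Jacobi map is injective on homologically trivial torsion cycles of codimension $2$ (\cite[Corollaire 4]{CSS}, together with \cite[Proposition 3.7]{Bl}). So (1) follows from Lemmas \ref{tors} and \ref{six}.

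If $\End(J)=\Z$, the Hodge group of $J$ is $\mathrm{Sp}_6$ \cite[\S2]{MZ}. The primitive part of $H^3(J,\Q)$ is then an irreducible Hodge structure with $h^{3,0}\neq0$, so algebraically trivial cycles map to $0$ in $\mathscr{J}/\iota(J)$. The order of $\mathfrak{z}(C)$ is thus a multiple of that of $\nu(C)$, which proves (2).\qed

\section{Uniqueness}
Let $\Sigma\subset M_3$ be the set of curves in Theorem \ref{main}. We will see in the proof of Lemma \ref{sheets} that it is a closed surface.

\begin{thm}\label{unique}
Let $V\subset M_3$ be an irreducible closed subvariety of dimension $\geq2$, not contained in the hyperelliptic locus. If $\nu(C)$ is torsion for $C$ very general in $V$, then $V=\Sigma$.
\end{thm}
\pr Call \emph{torsion surface} a normal irreducible projective surface $S$, with a family of stable curves of genus $3$, such that $S\to\overline M_3$ is finite and the very general fibre is a smooth quartic with $\nu$ torsion. By Baire's theorem a fixed multiple of $\nu$ then vanishes on all smooth fibres; the same holds on $V$. The stack $\overline{\mathcal M}_3$ has a finite cover by a projective variety \cite[\S2]{K}, so the closure of any non-hyperelliptic surface in $V$ is the image of a torsion surface. It is therefore enough to prove that every torsion surface maps into $\overline\Sigma$.

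Let $S$ be a torsion surface, and $\partial S$ the divisor of singular fibres. We will first determine $\partial S$ from a height formula, and then show that it determines $S$. We use two types of stable curves.
\begin{itemize}
\item \emph{Type} I: a smooth rational curve and a smooth curve $E$ of genus $1$, meeting in three nodes numbered $0,1,2$.
\item \emph{Type} II: two lines and a smooth conic. The lines meet at the node $0$, and they meet the conic at the nodes $1,2$ and $3,4$ respectively.
\end{itemize}
Let $D$ be a prime divisor on a resolution of $S$. The dual graph of the fibre at its general point has edge lengths $l_i$, the orders along $D$ of the smoothing parameters of the nodes.

\begin{lem}\label{graphs}
No fibre over $S$ lies in the closure $H$ of the hyperelliptic locus. The singular fibres are of type {\rm I} or {\rm II}, and finitely many are of type {\rm II}. Along each component of $\partial S$ we have $l_0=l_1=l_2$.
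\end{lem}
\pr We write the height of the Ceresa cycle as a sum of local terms, following Yamaki \cite{Y} and de Jong \cite{dJ}; the use of their positivity goes back to \cite{Y}.

Let $T\to S$ be a smooth projective curve whose general fibre is a smooth quartic. Since $\nu$ is torsion, the Hain--Reed form vanishes on $T$, so the Ceresa cycle has height zero \cite[Theorem D]{dJS}. By \cite[(1.4.2)]{Z} this means $\deg\lambda=\sum_{t\in T}\lambda(\Gamma_t)$, where $\lambda$ is the Hodge class and $\lambda(\Gamma_t)$ is Zhang's invariant of the metrized dual graph at $t$. Let $d_0$ and $d_1$ be the total lengths of the non-separating and of the separating edges of $\Gamma_t$, and $h$ the multiplicity of $H$ at $t$. Put
\[\mu=28\lambda(\Gamma_t)-3d_0-8d_1\,,\qquad\beta=28h+d_0+12d_1-9\mu\,.\]
As $[H]=9\lambda-\delta_0-3\delta_1$ \cite[\S3.H]{HM}, we have $\sum_t\beta=0$.

Cinkir \cite{Ci} has computed $\mu$ for all graphs of genus $3$. It is unchanged when the separating edges are contracted. After this, every graph other than the complete graph $K_4$ is obtained by giving length $0$ to some edges of the trivalent graph $L$ in which two double edges $\{1,2\}$, $\{3,4\}$ are joined by the edges $0$ and $5$. With the convention $0/0=0$, one has
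\[\mu=\frac{(l_0+l_5)r+4l_0l_5}{l_0+l_5+r}\,,\qquad\text{where}\quad r=\frac{l_1l_2}{l_1+l_2}+\frac{l_3l_4}{l_3+l_4}\,.\]
Assume $l_0\geq l_5$, and put $x=l_0-l_5$, $y=r+2l_5$. Then $\mu=2l_5+xy/(x+y)$. Since $(x+4y)(x+y)-9xy=(x-2y)^2$ and $4r\leq l_1+\dots+l_4$, we get
\[9\mu\leq18l_5+x+4y\leq d_0+24l_5\,.\]
Moreover $h\geq l_5$. Indeed, if $l_5>0$, the general deformation preserving the nodes $0$ and $5$ consists of two elliptic curves meeting at two points, and such a curve lies in $H$. Hence $\beta\geq4h+12d_1\geq0$, and $\beta=0$ implies
\begin{equation}\label{equal}
h=d_1=l_5=0\,,\qquad l_1=l_2\,,\qquad l_3=l_4\,,\qquad l_0=l_1+l_3\,.
\end{equation}
The fibre is then smooth, or of type I (with equal lengths), or of type II.

The same formula defines $\beta(D)$ for each prime divisor $D$ on a projective resolution of $S$. Taking for $T$ a general very ample curve, we see that $\sum\beta(D)D$ is numerically trivial. The curve with graph $K_4$ has no moduli, so $\beta(D)\geq0$ if $D$ is not exceptional. Intersecting with an ample class of $S$ gives $\beta(D)=0$ for these $D$. The intersection form is negative definite on exceptional divisors, so $\beta(D)=0$ for \emph{all} $D$.

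Thus $S$ does not meet $H$. Every point of $S$ is the image of some $D$, so each singular fibre is of type I, of type II, or has graph $K_4$. The curves of type II form an irreducible family of dimension $1$, whose closure contains the curve with graph $L$. So the general fibre along each component of $\partial S$ is of type I, and it remains to exclude $K_4$.

Let $u_1,u_2,u_3$ be the lengths of the edges at one vertex of $K_4$, and $x_1,x_2,x_3$ those of the opposite edges. Put $n=\sum x_i$ and $y_i=x_jx_k/n$, and let $e_k$ denote the elementary symmetric functions. Cinkir's formula (type XIV in \cite[\S6]{Ci}) can be written $\mu=P/Q$, with
\[P=e_3(u)+\sum_{i<j}u_iu_j(y_i+y_j)+e_1(u)e_2(y)\,,\qquad Q=e_2(u+y)\,.\]
So $\beta=0$ means that $R:=(e_1(u)+n)Q-9P$ vanishes.

Suppose that $K_4$ occurs at a point of $S$, and choose a branch of $\partial S$ there. The three nodes which persist on this branch have the same length $k$. They are the edges at one vertex, since the other three must form a cycle. On a resolution where the boundary has normal crossings, blow up repeatedly the point of the branch lying over the given point. We obtain divisors with positive lengths $(u_i+mk,x_i)$ for all $m\geq0$. Hence $R$ vanishes identically in $t$ for $u_i=2y_i+w_i+t$, with suitable real numbers $w_i$ of sum $0$.

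The coefficient of $t^2$ in $R$ is $3n-12e_1(y)$. When it vanishes, the coefficient of $t$ is $3\sum w_i^2$. When both vanish, the constant term is $36\,y_1y_2y_3>0$. This is a contradiction.\qed

\medskip
We now modify $\overline{\mathcal M}_3$ so as to record the ratios of the smoothing parameters. In the Kuranishi space of a curve of type I or II, let $s_i=0$ be the locus where the node $i$ persists. We replace this space by the chart with coordinates
\[\begin{array}{ll}
(s_1,\ \tau\,;\ \ z_0,\ z_2\,;\ \ s_2/s_1,\ s_0/s_1)&\text{in type I},\\[2pt]
(s_1,\ s_3\,;\ \ s_4/s_3,\ \rho\,;\ \ s_2/s_1,\ s_0/s_1s_3)\quad&\text{in type II},
\end{array}\]
where all the ratios range over $\C^*$. In type I, $\tau$ is the period of $E$ and $z_i=p_i-p_1$, where $p_0,p_1,p_2\in E$ are the nodes. In type II, $\rho$ is the cross-ratio of the four nodes on the conic. These charts glue with $\mathcal M_3$ to a smooth orbifold $\mathcal X$, with a normal crossing boundary $\partial\mathcal X$ given by $s_1=0$, resp.\ $s_1s_3=0$. By Lemma \ref{graphs} the ratios have trivial divisor on the normal surface $S$, so $S$ maps to $\mathcal X$. On $S$ we have $3\,\partial\mathcal X=\delta_0\equiv9\lambda$.

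Let $B$ be the normalization of $\partial\mathcal X$, together with an ordering of the three nodes which persist along the branch. It carries a family $(E,p_0,p_1,p_2)$ of stable pointed curves of genus $1$, with Hodge bundle $\lambda$. The torus $\T=\mathbb{G}_m^3/\mathbb{G}_m$ acts on $B$ by rescaling the three smoothing parameters. On the branch $s_1=0$ this is multiplication on the last two coordinates.

In type II we choose the coordinates so that, on the branch $s_1=0$,
\[E=\C^*/(s_3s_4)^{\Z}\,,\qquad(p_0,p_1,p_2)=(s_3,1,\rho)\,,\]
and we normalize $s_1,s_2$ in the same way on the branch $s_3=0$. The section $(2p_0-2p_1,2p_2-2p_1)$ of $\Pic^0(E)^2$ is $(2z_0,2z_2)$ in type I, and extends as $(s_3/s_4,\rho^2)$ in type II. It is transversal to the zero section. Its zero locus $B_0\subset B$ is thus a smooth $\T$-invariant surface, with normal bundle $\lambda^{-1}\oplus\lambda^{-1}$. Local coordinates on $B_0$ are $\tau$ (resp.\ $s_3$) and the two torus coordinates.

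\begin{lem}\label{two}
Let $T\to\partial S$ be a nonconstant map from a smooth projective curve, with a lift $T\to B$. Then $T$ maps into $B_0$, and $\deg\lambda_{|T}>0$. For each pair $i\neq j$ there is a point of $T$ of type {\rm II} at which $p_i$ and $p_j$ lie on the conic.
\end{lem}
\pr We get a semistable elliptic surface over $T$, with three disjoint sections $p_i$. Its singular fibres are of type $I_{2k}$, because $s_4/s_3$ is a unit. In each of them two sections meet the same component, and the third meets the opposite one. Put $\chi=\deg\lambda_{|T}=\frac1{12}\sum2k$. If $\chi=0$ the surface becomes a product on an \'etale cover, and disjoint sections have constant differences. This contradicts the finiteness of $S\to\overline M_3$, so $\chi>0$.

By \cite[Theorem 8.6]{S}, the height of $p_i-p_j$ is $2\chi-\sum k/2$, the sum being over the fibres in which $p_i$ and $p_j$ meet different components. The three heights add up to $6\chi-\sum k=0$, so they all vanish. The section $2(p_i-p_j)$ has height zero and meets the identity component of every fibre; by the same theorem it is zero. Finally, if $p_i$ and $p_j$ met different components of every singular fibre, the height of their difference would be $2\chi-3\chi<0$.\qed

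\medskip
At a point of $S$ of type II, each of $s_1$ and $s_3$ vanishes along some branch of $\partial S$. Applying the lemma to both branches, we get at such a point
\begin{equation}\label{one}
s_2/s_1=s_4/s_3=1\,.
\end{equation}

\begin{lem}\label{same}
Let $S,S'$ be torsion surfaces, $x\in\partial S$, $x'\in\partial S'$, and let $\phi$ be an isomorphism between the fibres at $x$ and $x'$. If the charts are identified by $\phi$, then $x$ and $x'$ have the same image.
\end{lem}
\pr The image of $B_0$ in the Kuranishi space is a smooth curve in type I, and a union of two smooth curves in type II. The germs $(\partial S,x)$ and $(\partial S',x')$ both map onto it. So the projective scheme $\partial S\times_{\overline{\mathcal M}_3}\partial S'$ contains a curve through $(x,x',\phi)$. A finite cover $T$ of its normalization has two maps to $B_0$ which define the same family of curves. They differ by a morphism $T\to\T$, which must be a constant $(\zeta_0:\zeta_1:\zeta_2)$. At a point where $p_i$ and $p_j$ lie on the conic, (\ref{one}) gives $\zeta_i=\zeta_j$. By Lemma \ref{two} the two maps coincide.\qed

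\begin{lem}\label{sheets}
Near the image of any point of $\partial S$, the closure of $\Sigma$ in a chart of $\mathcal X$ is a finite, nonempty union of graphs over the first two coordinates. Each of them contains the image of $\partial S$.
\end{lem}
\pr The nine lines $(a^3-b^3)(b^3-c^3)(c^3-a^3)=0$ meet in twelve points; let $\hat\P$ be the blow-up of the plane at these points. Observe that $3F$ is the Jacobian determinant of $aX+bY+cZ$, $X^3+Y^3+Z^3$ and $XYZ$. So the projective group of the Hesse pencil acts on our net. It is transitive on the twelve points, since they correspond to the twelve lines in the singular members of the pencil. It is therefore enough to study the boundary of $\hat\P$ in the two cases below. Recall that a first order deformation of an equation smooths a node if and only if it does not vanish there.

a) Near $(1:1:c)$ with $c^3\neq1$, we take $b=1$ and the coordinates $(a-1,c)$. The curve (\ref{split}) is of type I, and $\partial F/\partial a=X(Y^3-Z^3)$ does not vanish at its nodes. The function (\ref{j}) is the $j$-map of the modular curve $X(3)$, so $\tau$ is a local coordinate on the line $a=1$. Hence $(s_1,\tau)$ are local coordinates.

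b) Near the exceptional curve over $(1:0:0)$, we may put $(a,b,c)=(1,\epsilon^2,\epsilon^2\gamma)$. Replacing $Y,Z$ by $\epsilon Y,\epsilon Z$ and dividing by $t:=\epsilon^3$, we get the stable family
\[X\bigl(Y^3-Z^3+X^2(\gamma Z-Y)\bigr)+t\,YZ(Z^2-\gamma Y^2)=0\]
over the $(t,\gamma)$-plane, near $t=0$. For $t=0$ and $\gamma^3\neq1$ the curve is of type I, and the coefficient of $t$ does not vanish at the nodes. The cubic is a double cover of $\P^1$ branched at $\gamma$ and the cube roots of unity, so $\tau$ is a local coordinate on $t=0$. Again $(s_1,\tau)$ are local coordinates.

If $\gamma^3=1$ we may assume $\gamma=1$. The curve $X(Y-Z)(Y^2+YZ+Z^2-X^2)=0$ is of type II. At the nodes where the conic meets $X=0$, only the derivative of the equation in $t$ is nonzero. At those where it meets $Y=Z$, only the derivative in $\gamma$ is nonzero. So $(s_1,s_3)$ are local coordinates.

In all cases each $s_i$ has order $0$ or $1$ along each boundary branch, so these local families map to $\mathcal X$, isomorphically onto graphs. We also see that the moduli map extends to a morphism $\hat\P\to\overline M_3$, which sends the boundary finitely to the boundary. Thus $\Sigma$ is a closed surface in $M_3$, and its closure in each chart is a finite union of graphs.

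A curve of type I coming from $B_0$ is determined by $j(E)$, and there is only one such curve of type II. All of them occur in b). The remaining assertions follow from Lemma \ref{same}, applied to $S$ and to a torsion surface with image $\overline\Sigma$, which exists by Theorem \ref{main}.\qed

\medskip
\noindent\emph{End of the proof of Theorem \ref{unique}} : Suppose that $S$ does not map into $\overline\Sigma$. By Lemma \ref{sheets}, the graphs through the points of $\partial S$ form a finite unramified cover of $\partial S$. Let $W$ be one of them, with equations $f=(f_1,\dots,f_4)$, and let $s$ be a local equation of $\partial\mathcal X$. On $S$ the $f_i$ vanish along $\partial S$, but are not all zero. For each local branch $D$ of $\partial S$, consider the positive rational number
\[\min_i\ord_D(f_i)\,/\ord_D(s)\,.\]
It is constant under analytic continuation of the pair $(D,W)$, so it takes finitely many values. Let $p/q$ be the smallest one. Continuing a pair which attains it, we get a smooth projective curve $T$, finite over a component of $\partial S$. After a further finite cover $T$ lifts to $B$. The normal bundles of the graphs $W$ define a bundle $N$ of rank $4$ on $T$.

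Since $p/q$ is minimal and $S$ is normal, each monomial of degree $q$ in the $f_i$ is divisible by $s^p$. A change of the equations $f$ multiplies them by an invertible matrix, whose restriction to $T$ is the corresponding transition matrix of $N$. So $f^q/s^p$ defines a section of $\operatorname{Sym}^qN\otimes\O(-p\,\partial\mathcal X)$ on $T$, which is nonzero by the choice of $T$.

On the other hand $W$ meets $B$ transversally, along a curve which lies in $B_0$ and is transversal there to the orbits of $\T$. This gives an exact sequence
\[0\to\O_T^{\,2}\to N\to\lambda^{-1}\oplus\lambda^{-1}\to0\,.\]
As $\partial\mathcal X\equiv3\lambda$, the bundle $\operatorname{Sym}^qN\otimes\O(-p\,\partial\mathcal X)$ is a successive extension of line bundles of degree at most $-3p\deg\lambda_{|T}<0$. It has no nonzero section, a contradiction.\qed

\section{Complements}
Applying Theorem \ref{unique} to the surface of \cite{D}, we see that it is $\Sigma$. More generally, the two theorems together verify a prediction of the Bloch--Beilinson conjectures:

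\begin{cor}
If $\nu$ is torsion on an irreducible family of smooth plane quartics with at least two moduli, then $\mathfrak{z}_e$ has order $6$ in $CH_1(J)$ for every member $C$ and every $e$ with $4e=K_C$.\qed
\end{cor}

\begin{cor}
Let $C$ be a smooth plane quartic whose field of moduli has transcendence degree $\geq2$, and let $4e=K_C$. Then $\mathfrak{z}_e$ is torsion if and only if $C\in\Sigma$. If moreover $\End(J)=\Z$, then $\mathfrak{z}(C)$ has order $6$ for $C\in\Sigma$, and infinite order otherwise.
\end{cor}
\pr Suppose that $\mathfrak{z}_e$ is torsion, or that $\mathfrak{z}(C)$ is torsion and $\End(J)=\Z$. Either condition is preserved by $\operatorname{Aut}(\C)$, and implies that $\nu(C)$ is torsion. So $\nu$ is torsion at a very general point of the $\bar\Q$-Zariski closure of $C$ in $M_3$, and Theorem \ref{unique} gives $C\in\Sigma$. The rest is Theorem \ref{main}.\qed

\medskip
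The restrictions in these statements are needed. By \cite{LS}, the class $\mathfrak{z}(C)$ is torsion on the whole surface of Picard curves, and $\mathfrak{z}_e$ is torsion along infinitely many curves in that surface. We do not classify the components of dimension $\leq1$ of the torsion locus, nor the families with extra endomorphisms on which only $\mathfrak{z}(C)$ is torsion.

\end{document}
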